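# Hochschild cohomology and Kadison–Kastler stability of uniform Roe algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the bounded Hochschild cohomology $H^n(A,A)$ of a uniform Roe algebra $A$ vanishes for all $n\ge1$. This answers a question of Lorentz and Willett. No geometric hypothesis is needed, and the result also holds for quasi-local algebras. We then settle Kadison–Kastler stability for uniform Roe algebras of uniformly locally finite spaces. Stability holds in ZFC for Borel perturbations, and for all perturbations under the Open Colouring Axiom. Under the Continuum Hypothesis it fails for every infinite such space.

## 1. Introduction

Let $(X,d)$ be a countable metric space and $H=\ell_2(X)$. An operator on $H$ has *propagation at most $k$* if its $(x,y)$ entry vanishes whenever $d(x,y)>k$. The *uniform Roe algebra* $C_u^*(X)$ is the norm closure of the operators of finite propagation. The *quasi-local algebra* $C^*_{ql}(X)$ consists of the operators $T$ with $\|\chi_ST\chi_{S'}\|\to0$ uniformly as $d(S,S')\to\infty$. The space is *uniformly locally finite* (u.l.f.) if balls of each fixed radius have bounded cardinality.

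### Cohomology

An $n$-cochain on a C\*-algebra $A$ is a bounded $n$-linear map $\varphi:A^n\to A$. The groups $H^n(A,A)$ are defined by the coboundary
$$\partial\varphi(a_1,\dots,a_{n+1})=a_1\varphi(a_2,\dots)+\sum_{i=1}^n(-1)^i\varphi(\dots,a_ia_{i+1},\dots)+(-1)^{n+1}\varphi(\dots,a_n)a_{n+1}.$$

Lorentz and Willett [LW] proved that $H^1(C_u^*(X),C_u^*(X))=0$ for u.l.f. $X$. They asked whether the higher groups vanish, even for nuclear uniform Roe algebras. The best previous result is conditional: Lorentz [L] proved that $H^n$ vanishes if every class has a separately weak\* continuous representative.

**Theorem A.** *Let $X$ be any countable metric space, and let $A$ be $C_u^*(X)$ or $C^*_{ql}(X)$. Then $H^n(A,A)=0$ for all $n\geq1$. Every $n$-cocycle $\varphi$ has a primitive of norm at most $2(n+2)^n\|\varphi\|$.*

Local finiteness is not assumed. Replacing $X$ by $X\times\mathbb N$ with fibres of diameter one therefore also covers the band-dominated operators on $\ell_2(X;\ell_2)$.

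### Perturbations

For C\*-algebras on the same Hilbert space, $d_{KK}(A,B)$ is the Hausdorff distance between their unit balls. The problem of Kadison and Kastler [KK] asks whether sufficiently close algebras are isomorphic, or even conjugate by a unitary near $1$.

Injective von Neumann algebras are stable [Ch], and so are separable nuclear C\*-algebras [CSSWW], the latter without norm control on the unitary. There are nonseparable counterexamples [CC]. Recent preprints announce vanishing cohomology and stability for all von Neumann algebras [O1, O2]. The uniform Roe algebra of an infinite u.l.f. space is neither separable nor a von Neumann algebra, and I know of no earlier stability theorem for one.

Call $B\subseteq\mathcal B(H)$ *Borel* if its unit ball is Borel in the weak operator topology. Write OCA for Todorčević's Open Colouring Axiom, stated in §4, and CH for the Continuum Hypothesis. Each is consistent with ZFC if ZFC is consistent.

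**Theorem B.** *Let $X$ be u.l.f. and $A=C_u^*(X)$.*

1. *Let $B\subseteq\mathcal B(H)$ be a C\*-algebra with $\gamma=d_{KK}(A,B)\le10^{-5}$. If $B$ is Borel, or if OCA holds, then $uBu^*=A$ for a unitary $u$ with $\|u-1\|\le4\gamma$.*
2. *If CH holds and $X$ is infinite, there are C\*-algebras $B\subseteq\mathcal B(H)$ arbitrarily close to $A$ and not isomorphic to $A$.*

In particular, Kadison–Kastler stability of $C_u^*(\mathbb Z)$ is independent of ZFC.

**Corollary C.** *There are universal constants $\gamma_0,C>0$ with the following property. Let $X$ be u.l.f., let $A\cong C_u^*(X)$ and $B$ be C\*-algebras on any Hilbert space, and suppose $\gamma=d_{KK}(A,B)\le\gamma_0$. Assume either OCA, or that $B\cong C_u^*(Y)$ for a u.l.f. space $Y$. Then there is an isomorphism $\theta:A\to B$ with $\|\theta(a)-a\|\le C\gamma\|a\|$.*

In the second case $X$ and $Y$ are therefore bijectively coarsely equivalent, by the isomorphism rigidity theorem of [V].

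### Method

The starting point is an idea of Braga, Farah and Vignati [BFV, Theorem 4.3]. They show that the strongly continuous part of an embedding $C_u^*(X)\to C_u^*(Y)$ still takes values in $C_u^*(Y)$, provided that the embedding preserves compact operators or $Y$ has property A. A failure would be witnessed on a sequence of disjoint finite sets, while the singular part vanishes on some member of any uncountable almost disjoint family.

Lemma 2 carries this out for arbitrary bounded linear maps, with no geometric hypothesis. This supplies the step missing in [L]. Lemma 3 is a counterpart for nonlinear maps. Other borrowed techniques are credited where they are used.

## 2. Weak limits that stay in the algebra

We assume that $X$ is infinite, since the results are classical for matrix algebras. Let $\mathcal K$ be the compact operators, $D=\ell_\infty(X)$, and $p_m\in D$ the projection onto the first $m$ points of $X$. The compact group $G=\{\pm1\}^X\subseteq D$ spans a dense subspace of $D$. Integrals over compact groups use Haar probability measure. For $S\subseteq X$ put $T_S=\chi_ST\chi_S$.

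Closed balls of $\mathcal B(H)$ carry the weak\* topology, which is compact and metrizable. A bounded operator-valued function is *measurable* if its matrix entries are.

Let $P_k$ be the weak\* closed space of operators of propagation at most $k$. Put
$$q_k(T)=\begin{cases}\operatorname{dist}(T,P_k)&\text{if }A=C_u^*(X),\\ \sup\{\|\chi_ST\chi_{S'}\|:d(S,S')>k\}&\text{if }A=C^*_{ql}(X).\end{cases}$$
These seminorms decrease with $k$, are dominated by the norm, and satisfy $q_k(T_S)\le q_k(T)$. They are weak\* lower semicontinuous. In the first case this holds because the sum of $P_k$ and a closed ball is weak\* closed.

Put $N=\lim_kq_k$. Then $A=\{T:N(T)=0\}$, so $A$ is Borel. For $A=C_u^*(X)$ we have $N(T)=\operatorname{dist}(T,A)$.

The first lemma takes the place of the Baire category lemma of Braga and Farah [BF, Lemma 4.9].

**Lemma 1.** *If $f$ is a bounded measurable map from a probability space to $\mathcal B(H)$, then*
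$$q_k\Big(\int f\Big)\le\int q_k(f),\qquad N\Big(\int f\Big)\le\int N(f).$$
*In particular, if $f$ takes values in $A$, then $\int f\in A$.*

*Proof.* By lower semicontinuity, $q_k(f)$ is measurable. By Hahn–Banach, $q_k$ is the supremum of $|\omega|$ over the weak\* continuous functionals $\omega$ that it dominates. This gives the first inequality. The second follows by dominated convergence. ∎

**Lemma 2.** *Let $\varphi:D\to A$ be bounded and linear. Then $T=\text{w}^*\text{-}\lim_m\varphi(p_m)$ exists and belongs to $A$.*

*Proof.* For orthogonal projections $r_k\in D$ and a normal functional $\omega$, we have $\sum_k|\omega(\varphi(r_k))|\le\|\omega\|\|\varphi\|$. Hence the limit exists.

Suppose $N(T)>\varepsilon>0$. Since $\varphi(p_m)\in A$, for all $k$ and $m$ we have
$$\liminf_l q_k(\varphi(p_l-p_m))\ge q_k(T-\varphi(p_m))\ge N(T)>\varepsilon.$$
So there are mutually orthogonal projections $r_k\in D$ with $q_k(\varphi(r_k))>\varepsilon$. For $\lambda\in\ell_\infty(\mathbb N)$ define, using weak\* sums,
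$$\Phi(\lambda)=\varphi\Big(\sum_k\lambda_kr_k\Big),\qquad\Phi_0(\lambda)=\sum_k\lambda_k\varphi(r_k).$$

Each matrix entry of $\Phi-\Phi_0$ is a bounded functional $\mu$ vanishing on $c_0$. If $L_1,\dots,L_m\subseteq\mathbb N$ have finite pairwise intersections, then $\sum_i\|\mu|_{\ell_\infty(L_i)}\|\le\|\mu\|$. Fix an uncountable family of infinite subsets of $\mathbb N$ with finite pairwise intersections. Each $\mu$ vanishes on $\ell_\infty(L)$ for all but countably many members $L$ of this family. There are only countably many matrix entries, so $\Phi=\Phi_0$ on $\ell_\infty(L)$ for some infinite $L$.

On $\{\pm1\}^L$ the map $\Phi_0$ is therefore both weak\* continuous and $A$-valued. For $k\in L$ we have $\varphi(r_k)=\int\lambda_k\Phi_0(\lambda)\,d\lambda$. Lemma 1 gives
$$\varepsilon<\int_{\{\pm1\}^L}q_k(\Phi_0(\lambda))\,d\lambda\qquad(k\in L).$$
The right side tends to $0$ by dominated convergence, a contradiction. ∎

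## 3. Proof of Theorem A

We use the following identity. Suppose that an $m$-cochain $\psi$ vanishes whenever one of its first $j$ arguments lies in a set $W$. For $w\in W$ and $i\le j$, only two terms of the coboundary survive:
$$\partial\psi(\dots,a_{i-1},w,a_i,\dots)=(-1)^{i-1}\big[\psi(\dots,a_{i-1}w,a_i,\dots)-\psi(\dots,a_{i-1},wa_i,\dots)\big].\tag{1}$$
For $i=1$ the first term means $w\psi(a_1,\dots)$. If $j=m$, the identity also holds for $i=m+1$, with second term $\psi(\dots,a_m)w$. When the bracket always vanishes, we call $\psi$ *$W$-balanced at $i$*.

Fix an $n$-cocycle $\varphi$ on $A$.

**Step 1: adjoining the support of the compact operators.** A bounded multilinear map $A^n\to\mathcal B(H)$ extends, with the same norm, to a separately weak\* continuous map on $(A^{**})^n$. This is [JKR, Theorem 2.3], applied in the universal representation. Extend $\varphi$ in this way.

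Let $A^{**}$ act on $\mathcal B(H)$ through the normal extension $\pi$ of the inclusion $A\subseteq\mathcal B(H)$. By separate continuity, the extension of $\varphi$ is a cocycle.

Since $(p_m)$ is an approximate unit of the ideal $\mathcal K$, it converges weak\* in $A^{**}$ to a central projection $z$, and $\pi(z)=1$. Put $\tilde A=A+zA$, so that $\pi(\tilde A)=A$. We claim that
$$\varphi(\tilde A^n)\subseteq A.$$
It suffices to consider arguments in $A\cup zA$. Induct on the number of arguments taken from $zA$. If one of them is $za$, then $f\mapsto\varphi(\dots,fa,\dots)$ maps $D$ into $A$ by induction. Lemma 2 gives
$$\varphi(\dots,za,\dots)=\text{w}^*\text{-}\lim_m\varphi(\dots,p_ma,\dots)\in A.$$

Let $\mathcal C^m$ be the space of bounded $m$-linear maps $\tilde A^m\to A$ that are separately sequentially continuous for the weak\* topologies of $A^{**}$ and $\mathcal B(H)$. Put $\mathcal C^0=A$. Then $\varphi\in\mathcal C^n$ and $\partial\mathcal C^m\subseteq\mathcal C^{m+1}$.

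**Step 2: averaging.** We apply the normalization procedure of [JKR] to the group
$$\Gamma=\{zg\pm(1-z):g\in G\}\subseteq\tilde A.$$
Its elements are commuting self-adjoint unitaries. Since $zg=\sum_xg(x)\chi_{\{x\}}$ weak\* in $A^{**}$, the group $\Gamma$ is weak\* homeomorphic to $G\times\{\pm1\}$.

Put $\varphi_0=\varphi$. Let $1\le k\le n$, and suppose that $\varphi_{k-1}\in\mathcal C^n$ is a cocycle vanishing whenever one of its first $k-1$ arguments is in $\Gamma$. Define
$$\psi_k(a_1,\dots,a_{n-1})=\int_\Gamma\varphi_{k-1}(a_1,\dots,a_{k-1}u,u,a_k,\dots,a_{n-1})\,du.$$
For $k=1$ the integrand means $u\varphi_0(u,a_1,\dots,a_{n-1})$.

The integrand is the diagonal restriction of a separately continuous function on the metrizable space $\Gamma\times\Gamma$, so it is Borel. Lemma 1 and dominated convergence give $\psi_k\in\mathcal C^{n-1}$. We claim that
$$\varphi_k=\varphi_{k-1}+(-1)^k\partial\psi_k$$
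vanishes whenever one of its first $k$ arguments is in $\Gamma$.

By (1), $\varphi_{k-1}$ is $\Gamma$-balanced at each $i<k$. Hence $\psi_k$ is also $\Gamma$-balanced there. Moreover $\psi_k$ vanishes when one of its first $k-1$ arguments is in $\Gamma$. Applying (1) to $\psi_k$ proves the claim for positions $i<k$.

For position $k$, let $w\in\Gamma$ and expand
$$\partial\varphi_{k-1}(a_1,\dots,a_{k-1}u,u,w,a_{k+1},\dots,a_n)=0,$$
with the same convention when $k=1$. The first $k-1$ terms vanish, since they have $u$ in position $k-1$. The next term is $(-1)^{k-1}\varphi_{k-1}(\dots,a_{k-1},w,a_{k+1},\dots)$. Integrate over $u$, substituting $uw$ for $u$ in the term after that. The remaining terms then add up to $-\partial\psi_k(\dots,a_{k-1},w,a_{k+1},\dots)$. This proves the claim.

By construction,
$$\|\psi_k\|\le\|\varphi_{k-1}\|,\qquad\|\varphi_k\|\le(n+2)\|\varphi_{k-1}\|.\tag{2}$$

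The cocycle $\varphi_n$ vanishes whenever an argument is in the closed span of $\Gamma$, which contains $zD$. By (1), the central element $z$ can be moved from outside $\varphi_n$ onto any argument. Since $\pi(z)=1$, the restriction $\rho=\varphi_n|_{A^n}$ vanishes whenever an argument is in $D$.

**Step 3: a primitive in $\mathcal B(H)$.** Let $U_m$ be the finite group of signed permutation matrices in $p_m\mathcal B(H)p_m$. It spans that corner. Put
$$\tau_m(a_1,\dots,a_{n-1})=\frac1{|U_m|}\sum_{u\in U_m}u^*\rho(u,a_1,\dots,a_{n-1}).$$
Average the identity $u^*\partial\rho(u,a_1,\dots,a_n)=0$ over $U_m$. This gives $p_m\rho(a_1,\dots,a_n)=\partial\tau_m(a_1,\dots,a_n)$ for $a_1\in U_m$, and hence for all $a_1\in p_m\mathcal B(H)p_m$.

Let $\tau:A^{n-1}\to\mathcal B(H)$ be a pointwise weak\* cluster point of $(\tau_m)$. Then $\|\tau\|\le\|\rho\|$, and the cocycle $\rho'=\rho-\partial\tau$ vanishes when its first argument is compact. For $c\in\mathcal K$,
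$$0=\partial\rho'(c,a_1,\dots,a_n)=c\,\rho'(a_1,\dots,a_n).$$
Thus $\rho=\partial\tau$.

**Step 4: the primitive takes values in $A$.** Both $\tau$ and $\partial\tau$ vanish whenever an argument is in $D$. By (1), $\tau$ is $D$-balanced at every position. If $n=1$, this says that $\tau\in D'=D$.

Otherwise put $m=n-1$, and let $a_1,\dots,a_m\in A$ be contractions. Suppose $d(S,S')>m(k+1)$. Put $S_0=S$, and let $S_i$ be the closed $(k+1)$-neighbourhood of $S_{i-1}$. Then $S_m\cap S'=\emptyset$ and
$$\|\chi_{S_{i-1}}a_i-\chi_{S_{i-1}}a_i\chi_{S_i}\|\le q_k(a_i).$$
Moving these projections through $\tau$ from left to right gives
$$\|\chi_S\,\tau(a_1,\dots,a_m)\,\chi_{S'}\|\le\|\tau\|\sum_iq_k(a_i).$$
So $\tau$ sends quasi-local arguments to a quasi-local operator, and arguments of finite propagation to an operator of finite propagation. For either choice of $A$, it follows that $\tau(A^m)\subseteq A$.

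On $A$ we now have $\varphi=\partial\big(\tau-\sum_{k=1}^n(-1)^k\psi_k\big)$. By (2), this primitive has norm at most $\sum_{k=0}^n(n+2)^k\|\varphi\|\le2(n+2)^n\|\varphi\|$. ∎

## 4. A lifting lemma

From now on $X$ is infinite and u.l.f., $A=C_u^*(X)$, and $N=\operatorname{dist}(\cdot,A)$.

OCA [T] is the following statement: *a graph on a separable metrizable space with open edge relation either has an uncountable clique or is a countable union of independent sets.*

**Lemma 3.** *Assume OCA. Let $\Omega$ be a closed ball about $0$ in $\mathcal B(H)$, let $\eta>0$, and let $e:G\to\Omega$ be any map with*
$$N\big((e(g)-e(h))_{\{g=h\}}\big)<\eta\qquad(g,h\in G).\tag{3}$$
*Then there is a Borel map $\tilde e:G\to\Omega$ with $N(e(g)-\tilde e(g))\le8\eta$ for all $g$.*

The device of putting labels on the vertices comes from Moore [M] and De Bondt–Farah–Vignati [DFV].

*Proof.* A *$j$-test* is a triple $(F,\sigma,M)$, where $F\subseteq X$ is finite, $\sigma\in\{\pm1\}^F$, and $M=M_F$ is a matrix over $\mathbb Q+i\mathbb Q$ with $q_j(M)>6\eta$. A pair of points $(g,T),(h,T')$ of $G\times\Omega$ *passes* this test if $g|_F=h|_F=\sigma$ and $(T-T')_F$ is at distance less than $\eta$ from $M$ or from $-M$.

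A *$j$-label* is a list of $32^j$ $j$-tests whose sets $F$ are pairwise disjoint. A pair *matches* the label if it passes all these tests. This is an open, symmetric condition. The set $\Lambda_j$ of $j$-labels is countable, and it is nonempty because $X$ is unbounded. Give it the discrete topology.

Let $\Pi=\{0,1\}^{\mathbb N}\times\prod_{j\geq0}\Lambda_j$, a Polish space, with coordinates indexed from $0$. Let $Y\subseteq G\times\Omega$ be the graph of $e$. Join two points $(z,\mu,y)$ and $(z',\mu',y')$ of $\Pi\times Y$ if $z\ne z'$ and, at the first index $j$ where $z$ and $z'$ differ, $\mu_j=\mu'_j$ and the pair $y,y'$ matches $\mu_j$. This edge relation is open.

**Step 1: there is no uncountable clique.** Suppose $Z$ is one. Its members have distinct first coordinates. Call a binary word $s$ *splitting* if both $s0$ and $s1$ begin first coordinates of members of $Z$. All members extending a splitting word $s$ have the same label $\mu_{|s|}$.

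Independently for each splitting $s$, choose a uniformly random test $(F_s,\sigma_s,M_s)$ from that label. Put
$$R_s=\bigcup\{F_t:t\ne s,\ |t|\ge|s|\},\qquad E_s=F_s\setminus R_s.$$
The sets $E_s$ are pairwise disjoint.

Fix $s$, put $j=|s|$, and condition on the test chosen at $s$. For $x\in X$, let $\xi_x$ be the indicator of the event $x\notin R_s$. Then
$$\|1-\xi_x\|_{L^2}^2\le\sum_{i\ge j}2^i32^{-i}\le4\cdot16^{-j}.$$
The matrix $M_s-\mathbb E[(M_s)_{E_s}]$ is the entrywise product of $M_s$ with the kernel
$$1-\langle\xi_x,\xi_y\rangle=\langle1-\xi_x,1\rangle+\langle\xi_x,1-\xi_y\rangle.$$
This kernel is a Schur multiplier of norm at most $4^{1-j}$, and Schur multipliers preserve $P_j$. Hence
$$\mathbb E\,q_j((M_s)_{E_s})\ge q_j\big(\mathbb E[(M_s)_{E_s}]\big)\ge(1-4^{1-j})\,q_j(M_s).$$

We always have $q_j((M_s)_{E_s})\le q_j(M_s)$. By Markov's inequality, the event $q_j((M_s)_{E_s})\le q_j(M_s)/2$ therefore has probability at most $8\cdot4^{-j}$. There are at most $2^j$ splitting words of length $j$. By Borel–Cantelli, we can fix an outcome and an integer $j_0$ such that
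$$q_{|s|}((M_s)_{E_s})>3\eta\quad\text{for all splitting }s\text{ with }|s|\ge j_0.\tag{4}$$

Choose $g_*\in G$ agreeing with $\sigma_s$ on $E_s$ for every $s$. For each member of $Z$, with $G$-coordinate $g$, condition (3) gives $j\ge j_0$ such that
$$q_j\big((e(g)-e(g_*))_{\{g=g_*\}}\big)<\eta.$$
Since $Z$ is uncountable, two members have the same $j$ and split at a word $s$ with $|s|\ge j$. Their coordinates $g,g'$ both agree with $g_*$ on $E_s$. Thus $q_{|s|}((e(g)-e(g'))_{E_s})<2\eta$. This pair passes the test chosen at $s$, so $q_{|s|}((M_s)_{E_s})<3\eta$. This contradicts (4).

**Step 2: a closed set with no matching pair.** By OCA, $\Pi\times Y=\bigcup_nI_n$ with each $I_n$ independent. For each $y\in Y$, Baire's theorem gives an $n$ and a basic open set $O\subseteq\Pi$ in which the $y$-section of $I_n$ is dense. We may take $O$ to prescribe exactly the coordinates $z_i,\mu_i$ with $i<j$, for some $j$.

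There are countably many triples $(n,O,j)$. So one triple works for all $y$ in a set $Y_0\subseteq Y$ whose projection $G_0$ to $G$ is nonmeagre.

No pair $y,y'\in Y_0$ matches a $j$-label $\ell$. Otherwise, choose points of $O$ in their respective sections with $z_j=0$, $z_j'=1$ and $\mu_j=\mu'_j=\ell$. This gives an edge inside $I_n$. Since matching is open, no pair in the compact set $\overline{Y_0}\subseteq G\times\Omega$ matches a $j$-label either.

**Step 3: every $(g,T)\in\overline{Y_0}$ satisfies $N(T-e(g))\le7\eta$.** Suppose not. Deleting finitely many rows and columns does not change $N$. By lower semicontinuity, there are pairwise disjoint finite sets $F_k$ with
$$q_k((T-e(g))_{F_k})>7\eta.$$
The elements of $G$ that agree with $g$ on infinitely many $F_k$ form a dense $G_\delta$ set. So some $h\in G_0$ has this property. By (3), infinitely many $k$ satisfy
$$h|_{F_k}=g|_{F_k}\quad\text{and}\quad q_j((T-e(h))_{F_k})>6\eta.$$
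Approximating $32^j$ of these matrices by rational ones gives a $j$-label matched by $(g,T)$ and $(h,e(h))$. This contradicts Step 2.

**Step 4: selection.** The projection of $\overline{Y_0}$ to $G$ is closed and nonmeagre. It therefore contains a cylinder $\{g:g|_F=\sigma\}$ with $F$ finite. A compact relation between metrizable spaces has a Borel selector [Ke], so on this cylinder there is a Borel map $g\mapsto T(g)$ with $(g,T(g))\in\overline{Y_0}$.

For $g\in G$, let $g'$ equal $\sigma$ on $F$ and $g$ elsewhere, and put $\tilde e(g)=T(g')$. Since $g$ and $g'$ agree on a cofinite set, (3) gives $N(e(g)-e(g'))<\eta$. Step 3 completes the proof. ∎

## 5. Stability

If $d_{KK}(A,B)\le\gamma$, then
$$N(b)\le\gamma\|b\|\quad(b\in B),\qquad\operatorname{dist}(T,B)\le N(T)+2\gamma\|T\|\quad(T\in\mathcal B(H)).\tag{5}$$
Put $\varepsilon(B)=\sup_{g\in G}\operatorname{dist}(g,B)$, so that $\varepsilon(B)\le\gamma$.

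**Lemma 4.** *Suppose that $d_{KK}(A,B)\le\gamma\le1/4$, and that $B$ is Borel or OCA holds. Then there is a unitary $u$ with*
$$\|u-1\|\le2\varepsilon(B),\qquad\varepsilon(uBu^*)\le1100\,\gamma\,\varepsilon(B).$$

*Proof.* We may assume $\varepsilon=\varepsilon(B)>0$. For each $g\in G$, choose a self-adjoint $e(g)$ with $\|e(g)\|\le2\varepsilon$ and $g+e(g)\in B$. If $B$ is Borel, the admissible pairs $(g,e(g))$ form a Borel set. The Jankov–von Neumann theorem [Ke, 18.1] then lets us choose $e$ Haar measurable.

Put $c(g,h)=e(gh)-ge(h)-e(g)h$. The element
$$(gh+e(gh))-(g+e(g))(h+e(h))=c(g,h)-e(g)e(h)$$
belongs to $B$ and has norm at most $7\varepsilon$. By (5),
$$N(c(g,h))\le7\gamma\varepsilon+4\varepsilon^2\le\kappa:=11\gamma\varepsilon.$$

Given $g,h$, put $t=gh$ and $S=\{g=h\}$. Since $t=1$ on $S$,
$$c(1,1)=-e(1),\qquad c(t,t)_S=e(1)_S-2e(t)_S,\qquad c(g,t)_S=(e(h)-e(g))_S-g\,e(t)_S.$$
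Thus $N(e(t)_S)\le\kappa$ and $N((e(h)-e(g))_S)\le2\kappa$.

Under OCA, apply Lemma 3 with $\eta=3\kappa$. In the Borel case take $\tilde e=e$. Either way we obtain a measurable $\tilde e$ with $\|\tilde e(g)\|\le2\varepsilon$ and $N(e(g)-\tilde e(g))\le24\kappa$. Define $\tilde c$ from $\tilde e$ by the formula for $c$. Then $N(\tilde c(g,h))\le73\kappa$.

Let $T=\int_Gg\,\tilde e(g)\,dg$. Invariance of Haar measure gives
$$\int_Gg\,\tilde c(g,h)\,dg=hT-Th-\tilde e(h).$$
By Lemma 1, $N([h,T]-e(h))\le97\kappa$. Put $W=(T-T^*)/2$. The self-adjoint part of $[h,T]-e(h)$ is $r=[h,W]-e(h)$. So $N(r)\le97\kappa$ and $\|r\|\le6\varepsilon$.

The unitary $u=\exp W$ satisfies $\|u-1\|\le2\varepsilon$ and
$$\|u^*hu-h-[h,W]\|\le2\|W\|^2\le8\varepsilon^2.$$
Since $h+[h,W]=(h+e(h))+r$, (5) gives
$$\operatorname{dist}(u^*hu,B)\le97\kappa+12\gamma\varepsilon+8\varepsilon^2\le1100\gamma\varepsilon.\qquad∎$$

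**Proof of Theorem B(1).** Put $B_0=B$, and apply Lemma 4 repeatedly to obtain $B_{j+1}=u_jB_ju_j^*$. Unitary conjugation preserves being Borel. We have $d_{KK}(B_j,B_{j+1})\le4\varepsilon(B_j)$ and $1100\cdot9\gamma<1/2$. By induction,
$$\varepsilon(B_j)\le2^{-j}\gamma,\qquad d_{KK}(A,B_j)\le\gamma+4\gamma\sum_{i<j}2^{-i}\le9\gamma.$$
The products $u_j\cdots u_0$ converge in norm to a unitary $u$ with $\|u-1\|\le4\gamma$. The algebra $B_\infty=uBu^*$ contains $G$, hence $D$, and $d_{KK}(A,B_\infty)\le9\gamma$. It remains to prove that $B_\infty=A$.

Let $v$ be a permutation matrix of finite propagation with $v^2=1$. Suppose $\beta=\operatorname{dist}(v,B_\infty)>0$. Choose $b=v+r\in B_\infty$ with $\|r\|\le2\beta$. For $g\in G$ put $g'=vgv\in G$. Then $gvg'=v$, so
$$r-grg'=b-gbg'\in B_\infty.$$
By (5), $N(r-grg')\le36\gamma\beta$. The integral $\int grg'\,dg$ is the diagonal part of $rv$ multiplied by $v$, so it lies in $A$. Lemma 1 gives $N(r)\le36\gamma\beta$. By (5) again,
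$$\beta=\operatorname{dist}(r,B_\infty)\le72\gamma\beta,$$
a contradiction. Thus $v\in B_\infty$.

For each $k$, the graph on $X$ with edges $0<d(x,y)\le k$ has bounded degree, so it is a finite union of matchings. Every operator of finite propagation is therefore a finite sum of operators $fv$, with $f\in D$ and $v$ as above. Hence $A\subseteq B_\infty$. Since $d_{KK}(A,B_\infty)<1$, Riesz's lemma gives equality. ∎

**Proof of Corollary C.** All implied constants are universal. We use the standard fact that projections at small distance $t$ are conjugate by a unitary within $O(t)$ of $1$.

Let $p\in A$ correspond to a rank-one projection of $C_u^*(X)$. Functional calculus gives a projection in $B$ within $O(\gamma)$ of $p$. After conjugating $B$, we may assume $p\in B$. Every contraction in $pBp$ is within $O(\gamma)$ of $pAp=\mathbb Cp$. Riesz's lemma gives $pBp=\mathbb Cp$.

Take a unit vector $\xi$ in the range of $p$. For $c\in A\cup B$ we have $\|c\xi\|=\|cp\|$. So $A\xi$ and $B\xi$ are closed subspaces whose unit balls are within $O(\gamma)$. Their orthogonal projections are then within $O(\gamma)$. After conjugating $B$ again, we may assume that these reducing subspaces coincide. Call the common subspace $H_0$.

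The representation of $A$ on $H_0$ is equivalent to the defining representation of $C_u^*(X)$. Closeness gives $\|b|_{H_0}\|\ge(1-O(\gamma))\|b\|$ for $b\in B$. So restriction to $H_0$ is faithful on $B$, and hence isometric.

If $B\cong C_u^*(Y)$, then $p$ corresponds to a rank-one projection there too, because $pBp=\mathbb Cp$ and $C_u^*(Y)$ contains the compact operators. In that case $B|_{H_0}$ is unitarily equivalent to $C_u^*(Y)$, and so is Borel.

Theorem B(1) now gives an isomorphism $\theta:A\to B$ with $\|(\theta(a)-a)|_{H_0}\|=O(\gamma)$ for contractions $a$. Choose $b\in B$ within $O(\gamma)$ of $a$. Then $\|\theta(a)-b\|=\|(\theta(a)-b)|_{H_0}\|=O(\gamma)$, so $\|\theta(a)-a\|=O(\gamma)$. Undoing the two conjugations changes only the constant. ∎

## 6. Instability under CH

We prove Theorem B(2) by a recursion in the spirit of Phillips and Weaver [PW]. Fix $0<\varepsilon\le1/4$.

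Since $X$ is unbounded, we can choose finite sets $X_n$, for $n\ge2$, such that $X_n$ is a union of $n$ closed balls of radius $n$ whose centres are more than $2n$ apart, and $d(X_m,X_n)>n$ for $m<n$.

Let $\mathcal U$ be the set of sequences $u=(u_n)$ of unitaries on $H$ with $u_n-1=(u_n-1)_{X_n}$ and $\|u_n-1\|\le\varepsilon$. For $u\in\mathcal U$, the operator $\hat u=1+\sum_n(u_n-1)$ is a unitary within $\varepsilon$ of $1$.

For $a$ of finite propagation, write $u\sim_av$ if $\|u_nau_n^*-v_nav_n^*\|\to0$. Modulo a finite-rank operator,
$$\hat ua\hat u^*-a=\sum_n(u_nau_n^*-a).$$
The $n$th summand is supported in a fixed-radius neighbourhood of $X_n$. These neighbourhoods are finite and eventually disjoint. Therefore
$$u\sim_av\quad\Longrightarrow\quad\hat ua\hat u^*-\hat va\hat v^*\in\mathcal K.\tag{6}$$

**Lemma 5.** *Let $C$ be a countable set of operators of finite propagation. There are $w\in\mathcal U$ and distinct centres $x_n,y_n$ of $X_n$ such that $w\sim_a1$ for all $a\in C$, and*
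$$w_n\delta_{x_n}=\cos\varepsilon\,\delta_{x_n}+i\sin\varepsilon\,\delta_{y_n}.$$

*Proof.* Fix $\eta>0$ and a finite self-adjoint set $F$ of operators of finite propagation. Put $f_x=\max(0,1-d(x,\cdot)/r)\in D$. For $a\in F$, the entries of $[a,f_x]$ are $O(1/r)$, and boundedly many are nonzero in each row and column. So we can fix $r$ such that $\|[a,f_x]\|<\eta$ for all $x\in X$ and $a\in F$.

Enumerate each ball of radius $r$, starting with its centre. Compressing $F$ to the ball gives a tuple of matrices of bounded size and norm. By total boundedness, for every sufficiently large $n\geq r$ there are two centres $x\neq y$ of $X_n$ whose $r$-balls have equal size and whose tuples differ by less than $\eta$ in norm.

Let $V$ be the partial isometry matching the two enumerations, so that $V\delta_x=\delta_y$. Put $t=f_yVf_x$. For $a\in F$,
$$[a,t]=[a,f_y]Vf_x+f_y(aV-Va)f_x+f_yV[a,f_x]$$
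has norm less than $3\eta$. The two balls are disjoint. Hence $h=t+t^*$ is a self-adjoint contraction supported on $X_n$ that exchanges $\delta_x$ and $\delta_y$, and $\|[a,h]\|<6\eta$.

Diagonalizing over $F$ and $\eta$ gives such contractions $h_n$ with $\|[a,h_n]\|\to0$ for all $a\in C$. For the finitely many initial $n$, let $h_n$ be the rank-two operator exchanging any two centres. Put $w_n=\exp(i\varepsilon h_n)$. ∎

By CH, list the operators of finite propagation as $(a_\alpha)_{\alpha<\omega_1}$. List as $(B_\alpha)_{\alpha<\omega_1}$ the unitary conjugates of $A$ at distance at most $2\varepsilon$ from $A$. We construct $u^\alpha\in\mathcal U$, increasing countable sets $C_\alpha$ of operators of finite propagation, and infinite sets $L_\alpha$ of indices, such that:

* (a) $u^\alpha\sim_au^\beta$ whenever $\beta<\alpha$ and $a\in C_\beta$.
* (b) $u_n^\alpha=1$ for $n\in L_\alpha$, and $L_\alpha\setminus L_\beta$ is finite for $\beta<\alpha$.
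* (c) $a_\alpha\in C_{\alpha+1}$, and some $c_\alpha\in C_{\alpha+1}$ satisfies $\hat u^{\alpha+1}c_\alpha(\hat u^{\alpha+1})^*\notin B_\alpha$.

Start with $u^0=1$, $C_0=\emptyset$ and $L_0=\{2,3,\dots\}$.

**Successor stages.** Split $L_\alpha$ into two infinite sets $L$ and $L_{\alpha+1}$. Apply Lemma 5 to $C_\alpha$. Put $v_n=w_n$ for $n\in L$, and $v_n=u^\alpha_n$ otherwise. Then $v\sim_au^\alpha$ for $a\in C_\alpha$.

Let $c_\alpha=\chi_{\{x_n:n\in L\}}$. It commutes with $\hat u^\alpha$. The operator
$$b=\hat vc_\alpha\hat v^*-\hat u^\alpha c_\alpha(\hat u^\alpha)^*$$
is a direct sum of $2\times2$ matrices of norm $\sin\varepsilon$. For $n\in L$, its $(y_n,x_n)$ entry has modulus $\sin\varepsilon\cos\varepsilon$. Since $d(x_n,y_n)\to\infty$,
$$N(b)\ge\cos\varepsilon\,\|b\|>2\varepsilon\|b\|.$$
By (5), $b\notin B_\alpha$. Put $C_{\alpha+1}=C_\alpha\cup\{a_\alpha,c_\alpha\}$. At least one of the choices $u^{\alpha+1}=v$ and $u^{\alpha+1}=u^\alpha$ satisfies (c), and both satisfy (a) and (b).

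**Limit stages.** Put $C_\alpha=\bigcup_{\beta<\alpha}C_\beta$. Choose ordinals $\alpha_k\uparrow\alpha$ and increasing finite sets $F_k\subseteq C_{\alpha_k}$ with union $C_\alpha$. By (a), there are $n_1<n_2<\cdots$ such that
$$\|u_n^{\alpha_k}a(u_n^{\alpha_k})^*-u_n^{\alpha_j}a(u_n^{\alpha_j})^*\|<1/k\qquad(n\ge n_k,\ j\le k,\ a\in F_j).$$
Put $u_n^\alpha=u_n^{\alpha_k}$ for $n_k\le n<n_{k+1}$, and $u_n^\alpha=1$ for $n<n_1$. Then $u^\alpha\sim_au^{\alpha_j}$ for $a\in F_j$, and (a) follows by transitivity.

Choose an infinite $L_\alpha$ almost contained in every earlier $L_\beta$, and reset $u_n^\alpha=1$ for $n\in L_\alpha$. This preserves (a), since each earlier $u^\beta_n$ equals $1$ for all but finitely many $n\in L_\alpha$.

**The algebra.** By (a), (c) and (6), if $a$ has finite propagation, the class of $\hat u^\alpha a(\hat u^\alpha)^*$ modulo $\mathcal K$ is eventually constant in $\alpha$. The same holds for every $a\in A$, because countable subsets of $\omega_1$ are bounded. The eventual values define a \*-homomorphism $A\to\mathcal B(H)/\mathcal K$. Let $B\subseteq\mathcal B(H)$ be the preimage of its range.

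For each $a\in A$, the algebra $B$ contains $\hat u^\alpha a(\hat u^\alpha)^*$ for all large $\alpha$. Since $\mathcal K\subseteq A$, every element of $B$ is of this form for some $a$ and $\alpha$. Hence $d_{KK}(A,B)\le2\varepsilon$.

By (a) and (6), $B$ contains the operator in (c). So $B\ne B_\alpha$ for every $\alpha$, and $B$ is not unitarily conjugate to $A$.

Finally, $\mathcal K$ is the smallest nonzero closed ideal of both $A$ and $B$. An isomorphism between them would restrict to an automorphism of $\mathcal K$, and so would be implemented by a unitary. Thus $B\not\cong A$. ∎
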